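\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathfrak M}
\newcommand{\PP}{\mathfrak P}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sT}{\mathsf T}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\newcommand{\se}{\mathsf e}
\newcommand{\tV}{\widetilde V}
\newcommand{\ba}{\mathbf a}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}

\begin{document}
\title{Mirror symmetry for Hilbert schemes and framed sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

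\begin{abstract}
We prove three-dimensional mirror symmetry between the Hilbert scheme of the orbifold $\C^2/\Z_m$ and the moduli space of rank $m$ framed sheaves on the plane. Their vertex functions are two bases of solutions of one system of $q$-difference equations, and the change of basis is the elliptic stable envelope. In particular, the Hilbert scheme of points in the plane is its own mirror.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation: level-rank duality}
Let $\E_m$ be the quantum toroidal algebra of type $\gl_m$. Its Fock module is the equivariant $K$-theory of the $\Z_m$-fixed loci in the Hilbert schemes of the plane. Feigin, Jimbo, Miwa and Mukhin \cite{FJMM} found $m$ commuting copies of $\E_1$ in a completion of $\E_m$. They used them to explain how these loci behave under the translations in the braid group.

Their construction was guided by coset models, which have two presentations related by the exchange of level and rank. This exchange was later lifted to the toroidal setting \cite{FJM1}, \cite{FJM2}. There the integrals of motion of $\E_m$ on a product of $n$ Fock modules are shown to commute with those of $\E_n$ on a product of $m$ Fock modules.

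Such integrals of motion are the classical limit of $q$-difference equations. These are the quantum Knizhnik--Zamolodchikov equations and the dynamical equations, the latter being built from the translations just mentioned \cite{OS}. One wants to know whether the duality holds for the equations themselves, and what it does to their solutions. We answer both questions for the Fock module of $\E_m$, in the weight spaces with equally many boxes of each color. The dual module is the product of $m$ Fock modules of $\E_1$.

\subsection{Motivation: mirror symmetry}
In geometry the same question is a central case of three-dimensional mirror symmetry. The vertex functions of a quiver variety count quasimaps to it in equivariant $K$-theory \cite{O}. They depend on K\"ahler and equivariant variables, and satisfy $q$-difference equations in both. For a mirror pair of varieties, Okounkov's conjecture (see \cite{AO}, \cite{KS}) makes two predictions.
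\begin{enumerate}
\item After the two kinds of variables are exchanged, the vertex functions of the two varieties satisfy the same equations.
\item The two resulting bases of solutions are related by the elliptic stable envelope. Hence the stable envelopes of each variety determine those of the other.
\end{enumerate}

The conjecture is known for hypertoric varieties \cite{SZ}, for cotangent bundles of full flag varieties \cite{D}, and for bow varieties of finite type $A$ \cite{BR}, \cite{BD}. Instanton moduli spaces are among the original mirror pairs in physics \cite{IS}, \cite{BHOO}, but they come from quivers with a cycle and are not covered by these results. Koroteev and Zeitlin \cite{KZ} treat them at the level of quantum $K$-theory rings, that is at $q=1$, by a limit from finite type. Kononov and Smirnov \cite{KS} derive consequences of the conjectural duality of stable envelopes. A related comparison of vertex functions with quantized Coulomb branches is made in \cite{DKK}. As far as we know, (1) and (2) have not been proved for the Hilbert scheme of an arbitrary number of points in the plane.

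\subsection{The plan of the paper and the main results}
Let $\M$ be the component of the $\Z_m$-fixed locus in $\mathrm{Hilb}_{mN}(\C^2)$ on which the tautological bundle is $N$ copies of the regular representation. Let $\M^!$ be the moduli space of framed sheaves on $\mathbb P^2$ of rank $m$ with $c_2=N$. For $m=1$ both are $\mathrm{Hilb}_N(\C^2)$.

Section \ref{vertex sec} fixes the notation and recalls two known theorems. It ends with our main results, Theorems \ref{main} and \ref{stab}, which are (1) and (2) for the pair $\M,\M^!$, for all $m$ and $N$.

In Section \ref{transf sec} we show that one vertex function of $\M$ equals one vertex function of $\M^!$, see Theorem \ref{transf}. We compute an integral in two ways, by Macdonald polynomials and by localization. The idea of writing the partition function of a cyclic quiver as a trace, and evaluating it in two dual bases, comes from physics, see for example \cite{As}.

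In Section \ref{inst sec} we show that this one function already determines the whole system of equations for $\M^!$, see Proposition \ref{propagate}. The method is cancellation of poles in a count of quasimaps, which goes back to \cite{G} and \cite{AO}. Section \ref{proof sec} completes the proofs.

We do not treat instantons of higher rank on $\C^2/\Z_m$ with $m>1$. We also do not compute the diagonal factors in Theorem \ref{stab}.

\section{Vertex functions}\label{vertex sec}
In this section we define the vertex functions and state the results.

\subsection{Characters}
Let $q,t$ be independent variables and let $s=q/t$. In analytic statements $q,t$ are algebraically independent complex numbers with $|q|<1$. We write $(u)_e=(1-u)\cdots(1-q^{e-1}u)$.

For a sum of monomials $\chi=\sum n_uu$ with integer coefficients, set
\[
\chi^*=\sum n_uu^{-1},\qquad \det\chi=\prod u^{n_u},\qquad \sP[\chi]=\prod(1-u)^{-n_u}.
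\]
The last expression is used only when $\chi$ has no constant term. Set
\[
\Pi[\chi]=\sP\Big[\frac{1-t}{1-q}\chi\Big],\qquad \Pi^![\chi]=\sP\Big[\frac{1-s}{1-q}\chi\Big].
\]
Thus $\Pi[u]=(tu)_\infty/(u)_\infty$. For $e\in\Z$, inverting each binomial gives
\begin{equation}\label{reflect}
\Pi^![tq^{-e}u^{-1}-tu^{-1}]=s^e\,\Pi^![q^eu-u].
\end{equation}

\subsection{The varieties}
Fix $N\ge1$. Let $\M(m,n)$ be the Nakajima variety of the cyclic quiver with vertices $1,\dots,m$, with dimension $N$ at each vertex and an $n$-dimensional framing at vertex $1$. A representation is stable if the framing generates it. Then $\M=\M(m,1)$ and $\M^!=\M(1,m)$.

All weights are weights of functions. The torus $A$ has coordinates $\ba=(b,\al_1,\dots,\al_{n-1})$. Here $b$ scales the arrow $m\to1$, the $\al_l$ act on the framing, and we put $\al_n=1$. The moment map has weight $s$. Let $X_c=x_{c,1}+\dots+x_{c,N}$ be the sum of the Chern roots at vertex $c$, and let $X_{m+1}=bX_1$. Define
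\[
\sR=\sum_{c=1}^mX_{c+1}X_c^*+\sum_{l=1}^n\al_lX_1,\qquad
\sT=\sR-\sum_{c=1}^mX_cX_c^*,\qquad \sC=\sT+s\sT^*.
\]
Then $\sC$ is the character of the cotangent bundle.

The fixed points of $A$ are the tuples of partitions $p=(\la^{(1)},\dots,\la^{(n)})$ with $N$ boxes at each vertex. The box in row $i$ and column $j$ of $\la^{(l)}$ lies at the vertex $c\in\{1,\dots,m\}$ defined by $1+j-i=c+mk$, $k\in\Z$. Its Chern root is
\[
\al_l^{-1}b^{-k}s^{1-i}.
\]
We denote the collection of these roots by $x_p$, and the values of $\sT,\sC$ at it by $\sT_p,\sC_p$.

By the theory of cores and quotients, $\M$ and $\M^!$ have the same number $\rho$ of fixed points. It is the number of $m$-tuples of partitions of total size $N$.

\subsection{Vertex functions}
A reverse plane partition on $p$ is a function $d$ from the boxes to $\Z_{\ge0}$ which weakly increases along rows and columns. Let $x_pq^{-d}$ be obtained by multiplying the root of each box $\square$ by $q^{-d_\square}$. Let $z_1,\dots,z_m$ be the K\"ahler variables, and let $z^d$ be the product of $z_c^{d_\square}$ over all boxes, $c$ being the vertex of $\square$. Define
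\[
V_p=\sum_dz^d\,\Pi[\sT(x_pq^{-d})-\sT_p].
\]
Its coefficients are rational functions of $q,t,\ba$. Write $\sT_p=\sT_p^0+\sT_p'$, where $\sT_p^0$ is the part independent of $\ba$, and set
\[
\Gamma_p=\Pi[\sT_p'],\qquad
\se_p=\exp\Big(-\sum_c\frac{\log z_c\,\log\det X_c|_p}{\log q}\Big),\qquad
\tV_p=\se_p\Gamma_pV_p.
\]

The series $V_p$ is the localization formula for the vertex function of \cite[Section 7]{O}, and $\tV_p$ is the normalized vertex function of \cite[Section 6]{AO}. In the notation of these papers $t=q/\hbar$. Their K\"ahler variables differ from ours by signs and by powers of $q$ and $\hbar^{1/2}$. Their normalization differs from ours by $q$-periodic factors and a common exponential.

\subsection{Difference equations}\label{diff sec}
A \emph{shift} multiplies each of the variables $z_c,b,\al_l$ by an integer power of $q$. Let $\D$ be the ring generated by the shifts and by the field $\mathbb K=\Q(q,t,z,\ba)$. The \emph{shift quotients} of a function are the ratios of its shifts to itself. A function is \emph{$q$-periodic} if all of them equal $1$.

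The shift quotients of $\se_p\Gamma_p$ lie in $\mathbb K$. Hence $D\tV_p$, for $D\in\D$, is $\se_p\Gamma_p$ times a formal series in $z$. The \emph{rank} of a left ideal of $\D$ is its codimension over $\mathbb K$.

We use two known theorems. In the first one, $\Psi$ is the capping operator and $\widehat V$ is the capped vertex, suitably normalized.

\begin{thm}[{\cite[Section 8]{O}, \cite{OS}, \cite{S}, \cite{AO2}}]\label{known1}
The row vector $(\tV_p)_p$ equals $\widehat V\Psi$, where $\widehat V$ is a row vector of rational functions and $\Psi$ is an invertible square matrix. Each shift multiplies $\Psi$ on the left by a matrix of rational functions. The series $V_p$ converge for small $z$, and continue meromorphically.
\end{thm}

Fix a chamber for $A$, and write $\ba\to0$ for the corresponding limit.

\begin{thm}[{\cite[Theorem 5]{AO}}]\label{known2}
There is an invertible matrix $\PP$ of $q$-periodic functions with the following properties.
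\begin{enumerate}
\item Up to multiplication on both sides by diagonal matrices, $\PP$ is the matrix of restrictions of the elliptic stable envelopes to the fixed points. In particular, it is triangular: if $\PP_{pr}\ne0$ and $p\neq r$, then the weights of $\prod_c\det X_c$ at $p$ and $r$ satisfy a strict inequality on the chamber, in a fixed direction.
\item We have $F_p:=\sum_r\PP_{pr}\tV_r=\se_p\se_p'G_p$, where $\log\se_p'$ is linear in $\log z,\log\ba$, and $G_p$ is meromorphic in $z$ and holomorphic in $\ba$ near $0$. Up to a non-zero constant and a rescaling of $z$, the value of $G_p$ at $\ba=0$ is the vertex function of the component $\{p\}$ of the fixed locus.
\end{enumerate}
\end{thm}

The component $\{p\}$ is a zero-dimensional quiver variety. Its vertex function has rational shift quotients, see the product formula in \cite{DS}.

\subsection{Statement of the results}
On $\M$ we write $a$ for the only equivariant variable $b$. Set
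\[
Z=z_1\cdots z_m,\qquad \beta_c=z_{c+1}\cdots z_m\quad(1\le c\le m),
\]
so that $\beta_m=1$. Objects attached to $\M^!$ carry the sign $!$. We identify the variables by
\begin{equation}\label{dict}
t^!=s,\qquad z^!=as^{-m},\qquad b^!=Z^{-1},\qquad \al_c^!=\beta_c^{-1}.
\end{equation}
This identifies the rings $\D$ of the two varieties. Define $\G$ by
\[
-\log q\,\log\G=\tbinom N2\log t\,\log a+\log s\,\log\Big(Z^{\binom{N+1}2}\prod_{c=1}^m\beta_c^N\Big).
\]

\begin{thm}\label{main}
An operator in $\D$ annihilates all $\tV_p$ if and only if it annihilates all $\G\tV_r^!$. This system of equations has rank $\rho$. Each of the two families is a basis of its solutions over the $q$-periodic functions.
\end{thm}

Let $\PP$ and $\PP^!$ be the matrices of Theorem \ref{known2} for $\M$ and $\M^!$, in the chambers $a\to0$ and $z_1,\dots,z_m\to0$ respectively.

\begin{thm}\label{stab}
There is a bijection $p\mapsto p^!$ between the fixed points of $\M$ and $\M^!$ with the following properties.
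\begin{enumerate}
\item There are non-zero $q$-periodic functions $c_p$ such that
\[
\G\tV^!_{p^!}=c_p\sum_r\PP_{pr}\tV_r.
\]
\item Up to multiplication on both sides by diagonal matrices, $(\PP^!_{p^!r^!})$ is the inverse of $(\PP_{pr})$.
\end{enumerate}
\end{thm}

The inverse of the stable envelope is the transpose of the stable envelope for the opposite chamber and polarization \cite{AO}. So part (2) is the mirror symmetry of elliptic stable envelopes, up to normalization.

\section{A transformation formula}\label{transf sec}
In this section we compare two special vertex functions. They belong to the row $p_0=(mN)$ in $\M$ and to the column $p_1=(\emptyset,\dots,\emptyset,(1^N))$ in $\M^!$.

\subsection{Two power series}
At $p_0$ every $X_c$ equals $1+a^{-1}+\dots+a^{1-N}$. Hence $\sT_{p_0}=a+a^2+\dots+a^N$. Set
\[
\Xi(z,a)=\Gamma_{p_0}V_{p_0}=\sum_{0\le d_1\le\dots\le d_{mN}}z^d\,\Pi[\sT(x_{p_0}q^{-d})].
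\]
With $d_0=0$, the part of $\sT(x_{p_0}q^{-d})$ independent of $a$ is $\sum_j(q^{d_{j-1}-d_j}-1)$. It contributes the factor
\begin{equation}\label{trunc}
\prod_{j=1}^{mN}\ \prod_{i=1}^{d_j-d_{j-1}}\frac{1-tq^{-i}}{1-q^{-i}}.
\end{equation}
Apart from $\Gamma_{p_0}$, the other factors have the form $\Pi[q^eu-u]^{\pm1}$ with $u$ a non-zero power of $a$. They are regular at $a=0$. So $\Xi$ is a power series in $z$ and $a$, and its coefficients lie in $\Q(q)[t^{\pm1}]$.

For $0\le d_1\le\dots\le d_N$ put $\xi_r=(tZ)^{r-1}q^{d_r}$ and
\[
\sS(d)=t(Z-1)\sum_{r\ge r'}\frac{\xi_r}{\xi_{r'}}+(Z^{-1}-1)\sum_{r>r'}\frac{\xi_r}{\xi_{r'}}+t\sum_{c=1}^m\sum_{r=1}^N\beta_c\xi_r .
\]
Set
\[
\Xi^!(z,a)=\sum_{0\le d_1\le\dots\le d_N}a^{d_1+\dots+d_N}\,\Pi^![\sS(d)].
\]
Every monomial in $\sS(d)$ is divisible by $t$, and has non-negative exponents of $q$ and of each $z_c$. The part independent of $z$ is $\sum_rt(q^{d_r-d_{r-1}}-1)$, which contributes $\prod_r(t)_{d_r-d_{r-1}}/(q)_{d_r-d_{r-1}}$. So $\Xi^!$ is also a power series in $z$ and $a$ with coefficients in $\Q(q)[t^{\pm1}]$.

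\begin{thm}\label{transf}
We have $\Xi=\Xi^!$.
\end{thm}

For $N=1$ and $m=2$ this is Heine's transformation.

\subsection{An integral}
In this subsection $t=q^g$ with $g\in\Z_{>0}$. Let $k\in\Z_{>0}^m$ and $K=k_1+\dots+k_m$. Put
\[
\Delta(x_c)=\prod_{i\ne j}(x_{c,i}/x_{c,j})_g,\qquad \gamma=\big((t)_\infty/(q)_\infty\big)^{mN}.
\]
Let $I(k)$ be the constant term, in all the variables $x_{c,i}$, of
\[
\Pi[\sR]\prod_{c=1}^m\frac{\Delta(x_c)}{N!}(\det X_c)^{-k_c}.
\]
Here $\Pi[\sR]$ is expanded in powers of the monomials of $\sR$. Then $I(k)$ is a power series in $a$. We write $z=q^k$ for the specialization $z_c=q^{k_c}$.

\begin{lem}\label{mac}
We have $I(k)=\gamma\, a^{\binom N2K}\,\Xi^!(q^k,a)$.
\end{lem}
\begin{proof}
Let $P_\mu$ be the Macdonald polynomials in $N$ variables. They are orthogonal for the constant term pairing $\langle\,,\rangle'$ with weight $\Delta/N!$, and $P_{\mu+(1^N)}=x_1\cdots x_NP_\mu$. We use three formulas from \cite[Chapter VI, Sections 4, 6, 9]{M}. Write $\eta_i=q^{\mu_i}t^{N-i}$ and $\eta_i'=q^{\nu_i}t^{N-i}$.

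The Cauchy identity and the norm formula read
\[
\Pi[X'X^*]=\sum_\mu b_\mu P_\mu(x')P_\mu(x^{-1}),\qquad
b_\mu\langle P_\mu,P_\mu\rangle'=\Pi^!\Big[t\sum_i\eta_i-Nt\Big].
\]
The Pieri rule reads $\Pi[X]P_\mu=\sum_\nu\varphi_{\nu/\mu}P_\nu$. The sum is over $\nu_1\ge\mu_1\ge\nu_2\ge\dots\ge\nu_N\ge\mu_N$, and
\[
\varphi_{\nu/\mu}=\Pi^!\Big[t\sum_{i\le j}\Big(\frac{\eta_i'}{\eta_j}-\frac{\eta_i'}{\eta_j'}\Big)+\sum_{i<j}\Big(\frac{\eta_i}{\eta_j'}-\frac{\eta_i}{\eta_j}\Big)\Big].
\]

Expand each factor $\Pi[X_{c+1}X_c^*]$ by the Cauchy identity, with summation index $\mu^c$, and write $\mu=\mu^m$. Since $X_{m+1}=aX_1$, we get a factor $a^{|\mu|}$. At a vertex $c\ge2$, orthogonality gives $\mu^{c-1}=\mu^c+(k_c^N)$. At the vertex $1$ we first apply the Pieri rule to $\Pi[X_1]P_\mu$. Orthogonality then gives $\nu=\mu^1+(k_1^N)=\mu+(K^N)$.

The interlacing condition becomes $\mu_i\ge\mu_{i+1}+K$. Hence
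\[
\mu_{N+1-r}=(r-1)K+d_r,\qquad 0\le d_1\le\dots\le d_N.
\]
At $z=q^k$ we have $\eta_{N+1-r}=\xi_r$ and $\eta'=Z\eta$, and the variables attached to $\mu^c$ are $\beta_c\eta$. So the Pieri coefficient gives the first two sums in $\sS(d)$. The $m$ norms give the third sum and the factor $\Pi^![-mNt]=\gamma$. Finally, $|\mu|=\binom N2K+\sum_rd_r$.
\end{proof}

\begin{lem}\label{res}
Let $k^0\in\Z_{>0}^m$. If $k=Lk^0$ and $L$ is large enough, then $I(k)=\gamma\, a^{\binom N2K}\,\Xi(q^k,a)$.
\end{lem}
\begin{proof}
By \eqref{trunc}, only the terms with all $d_j-d_{j-1}<g$ survive in $\Xi$. So the right hand side is a finite sum.

We have $\Pi[u]=1/(u)_g$. Thus $\Pi[\sR]$ is the character of $\C[R_g]$, where $R_g$ is the space of representations of the framed oriented cycle in which each arrow is replaced by $g$ arrows of weights $1,q,\dots,q^{g-1}$. The symmetric Laurent polynomial
\[
\mathsf F=\prod_c\prod_{i\ne j}\prod_{h=1}^{g-1}(1-q^hx_{c,i}/x_{c,j})
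\]
is the character of a virtual module over $G=GL_N^m$. By the Weyl integration formula, $I(k)$ is the character of the $G$-invariants in $\mathsf F\otimes\C[R_g]\otimes\det^{-k}$.

Let $Y$ be the quotient by $G$ of the set of representations generated by the framing. This is the GIT quotient for $k^0$. It is smooth, and projective over an affine variety. By Serre's theorems, for large $L$ the series $I(k)$ is the equivariant Euler characteristic of $\mathsf F\otimes\det^{-k}$ on $Y$.

We localize first with respect to $a$. A fixed point is a chain of spaces $E_0=\C,E_1,E_2,\dots$. Here $E_0$ is the framing, and $E_j$ lies at the vertex $j$ mod $m$ and is a quotient of $E_{j-1}\otimes\C^g$. The chains with given dimensions form a component, which is a tower of Grassmann bundles. For each $j$, the class to be integrated contains the factor
\[
\prod_{i\ne i'}\prod_{h=1}^{g-1}(1-q^hx_i/x_{i'})
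\]
in the Chern roots $x_i$ of $E_j$.

Integrate from the top of the tower. Let $x_i'$ be the Chern roots of $E_{j-1}$. The push-forward along the $j$-th Grassmannian is a sum over the ways to choose the $x_i$ among the roots $q^{-h}x'_i$, $0\le h<g$. If $\dim E_j>\dim E_{j-1}$, every choice uses some $x_i'$ twice, and the displayed factor vanishes. Hence only one component contributes, namely the one with $\dim E_j=1$ for $j\le mN$.

On this component the fixed points of $q$ are isolated. Their Chern roots are $x=x_{p_0}q^{-d}$ with $0\le d_j-d_{j-1}<g$. The cotangent character of $Y$ is $\frac{1-t}{1-q}\sR-\sum_cX_cX_c^*$, and
\[
\mathsf F=\sP\Big[-\frac{q-t}{1-q}\Big(\sum_cX_cX_c^*-mN\Big)\Big].
\]
So the point $x$ contributes $\gamma\,\Pi[\sT(x)]\prod_c(\det X_c)^{-k_c}$. The last product is $a^{\binom N2K}z^d$ at $z=q^k$.
\end{proof}

\subsection{Proof of Theorem \ref{transf}}
Fix $t=q^g$ and a power of $a$. Its coefficient in $\Xi$ is a polynomial in $z$. Since $\Pi^![tu]=(qu)_{g-1}$, its coefficient in $\Xi^!$ is a rational function of $z$, regular at $z=0$ and at the points $z=q^k$.

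By Lemmas \ref{mac} and \ref{res}, the two coefficients agree at $z=q^{Lk^0}$ for every $k^0$ and all large $L$. These points are Zariski dense. Indeed, given a non-zero polynomial, choose $k^0$ which separates its monomials; the polynomial then vanishes for only finitely many $L$.

So $\Xi=\Xi^!$ for $t=q^g$. The coefficients of both series are Laurent polynomials in $t$, and $g$ is arbitrary. The theorem follows. \qed

\begin{cor}\label{ann}
The functions $\tV_{p_0}$ and $\G\tV^!_{p_1}$ have the same annihilator in $\D$.
\end{cor}
\begin{proof}
By \eqref{dict}, the Chern roots $x_{p_1}q^{-d}$ are the $\xi_r^{-1}$. We have $\sT^!(\xi^{-1})=\mathsf A+\mathsf B$ and $\sS(d)=\mathsf A+t\mathsf B^*$, where
\[
\mathsf A=(Z^{-1}-1)\sum_{r>r'}\frac{\xi_r}{\xi_{r'}},\qquad
\mathsf B=(Z^{-1}-1)\sum_{r\ge r'}\frac{\xi_{r'}}{\xi_r}+\sum_{c,r}\frac1{\beta_c\xi_r}.
\]
Note that
\[
\det\mathsf B=Z^{-\binom{N+1}2}\prod_c\beta_c^{-N}\prod_r\xi_r^{-m}.
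\]
Apply \eqref{reflect} to the change from $0$ to $d$. It produces the factor $s^{-m\sum d_r}$, so
\[
\Xi^!=\Pi^![\sS(0)]\,V^!_{p_1}\qquad\text{with }z^!=as^{-m}.
\]
Apply \eqref{reflect} to the shifts of $z$. It shows that $\Pi^![\sS(0)]$ has the same shift quotients as
\[
\Gamma^!_{p_1}\exp\Big(\frac{\log s\,\log\det\mathsf B|_{d=0}}{\log q}\Big).
\]
Finally,
\[
\log q\,\log\se_{p_0}=\tbinom N2\log a\,\log Z,\qquad
\log q\,\log\se^!_{p_1}=\tbinom N2\log(as^{-m})\log(tZ).
\]
Hence $\se_{p_0}\Pi^![\sS(0)]$ and $\G\,\se^!_{p_1}\Gamma^!_{p_1}$ have the same shift quotients. The claim now follows from $\tV_{p_0}=\se_{p_0}\Xi=\se_{p_0}\Xi^!$.
\end{proof}

\section{The moduli space of framed sheaves}\label{inst sec}
In this section we study $\M(1,n)$ by itself and omit the sign $!$. There is one K\"ahler variable $z$, and $p_1=(\emptyset,\dots,\emptyset,(1^N))$ as before.

\subsection{Cotangent weights}
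Put $t_1=b$ and $t_2=s/b$. For a partition $\la$ of length $\ell(\la)$, let
\[
U_\la=(1-t_2)\sum_{i\ge1}t_1^{\la_i}t_2^{i-1}.
\]
This is a polynomial of degree $\ell(\la)$ in $t_2$. We have $X|_p^*=\sum_l\al_l(1-U_{\la^{(l)}})/((1-t_1)(1-t_2))$. Substituting this into the definition of $\sC$ gives
\begin{equation}\label{cotangent}
\sC_p=\sum_{l,l'}\frac{\al_l}{\al_{l'}}\cdot\frac{s\,(1-U_{\la^{(l)}}U^*_{\la^{(l')}})}{(1-t_1)(1-t_2)}.
\end{equation}

Let $(B_1,B_2,I,J)$ be the ADHM data. The invariant functions are generated by the traces of words in $B_1,B_2$ and by the matrix entries of $J(\text{word})I$. Their weights form the set
\[
\Sigma=\{t_1^it_2^j: i,j\ge0,\ i+j>0\}\cup\{\al_l\al_{l'}^{-1}t_1^it_2^j: i,j\ge1\}.
\]
Fix a cocharacter $\sigma_0$ of $A$ which is negative on $b,\al_1,\dots,\al_{n-1}$ and non-zero on all monomials of all $\sC_p$.

\begin{lem}\label{weights}
\begin{enumerate}
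\item The character $\sC_p$ determines $p$.
\item If $p\ne p_1$, then $\sC_p$ contains a monomial $w$ such that $\langle\sigma_0,w\rangle>0$, no power $w^k$ with $k\in\Z$ lies in $\Sigma$, and no $sw^k$ with $k\ge1$ occurs in $\sC_p$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{cotangent}, it is enough to show that $U_\la U_\mu^*$ determines the pair $(\la,\mu)$. We then apply this to the terms with $l\ne l'$ if $n>1$, and to the only term if $n=1$.

The degree of $U_\la U_\mu^*$ in $t_2$ is $\ell=\ell(\la)$. If $\ell>0$, the top coefficient is $(1-t_1^{\la_\ell})t_1^{-\mu_1}$, which gives $\la_\ell$ and $\mu_1$. Suppose that $\la_\ell,\dots,\la_{\ell-j+1}$ and $\mu_1,\dots,\mu_j$ are known, where $1\le j<\ell$. Up to known terms, the coefficient of $t_2^{\ell-j}$ is
\[
t_1^{-\mu_{j+1}}-t_1^{\la_\ell-\mu_{j+1}}-t_1^{\la_{\ell-j}-\mu_1}.
\]
If this has a positive term, that term is $t_1^{-\mu_{j+1}}$. Otherwise the first and third terms cancel, and only the second remains. In both cases we find $\mu_{j+1}$, and then $\la_{\ell-j}$. So we find $\la$, and then $U_\mu$ by division.

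(2) Let $\mu=\la^{(n)}$. If some $\la^{(l)}$ with $l<n$ is non-empty, let $\la$ be this partition. Otherwise let $l=n$ and $\la=\mu$; in that case $\la_1\ge2$, because $p\neq p_1$.

Give $t_2$ degree $1$ and $t_1$ degree $-1$. The top terms of $U_\mu$, $U_\la^*$ and $(1-t_1)(1-t_2)$ are $t_2^{\ell(\mu)}$, $t_1^{-\la_1}$ and $-t_2$. So the part of $\sC_p$ proportional to $\al_l^{-1}$ has a unique monomial of top degree,
\[
w=\al_l^{-1}\,t_1^{1-\la_1}t_2^{\ell(\mu)}.
\]
Clearly $\langle\sigma_0,w\rangle>0$.

Suppose that $l<n$. Then only $k=\pm1$ can give $w^k\in\Sigma$ or $sw^k\in\sC_p$. The exponent of $t_1$ in $w$ and the exponent of $t_2$ in $w^{-1}$ are not positive, so $w^{\pm1}\notin\Sigma$. The monomial $sw$ has the same degree as $w$, so it does not occur in $\sC_p$.

Suppose that $l=n$. Then the two exponents of $w$ have opposite signs, so no power of $w$ lies in $\Sigma$. The degree of $w$ is positive. Hence $sw^k$ has degree at least that of $w$, and does not occur in $\sC_p$.
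\end{proof}

\subsection{Independence}
Call two functions of $\ba$ \emph{similar} if their ratio, multiplied by some non-zero rational function, has only monomial shift quotients. Constant factors are allowed in these monomials.

\begin{lem}\label{similar}
If $p\ne r$, then $\Gamma_p$ and $\Gamma_r$ are not similar.
\end{lem}
\begin{proof}
Suppose that $h\Gamma_p/\Gamma_r$ has monomial shift quotients. Comparing leading coefficients shows that their constants lie in $\Q(q,t)$. The conditions on $h$ are linear, so we may take its coefficients in $\Q(q,t)$. We may also assume that $h$ has a finite non-zero limit at $q=1$.

Consider the shift by $\sigma_0$ and let $q\to1$. The quotient of $h$ tends to $1$. Up to a signed monomial, the quotient of $\Gamma_p$ tends to
\[
\prod_{w\in\sC_p}(1-w)^{\langle\sigma_0,w\rangle}.
\]
The binomials $1-w$, with $w$ taken up to inversion, are multiplicatively independent modulo monomials.

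Let $\nu(w)$ be the coefficient of $w$ in $\sC_p-\sC_r$. We conclude that $\nu(w)=\nu(w^{-1})$ for all $w$. Since $\sC=s\sC^*$, we also have $\nu(w^{-1})=\nu(sw)$. As $\nu$ has finite support, it is zero. By Lemma \ref{weights}, $p=r$.
\end{proof}

\begin{cor}\label{rank}
Let $\rho$ be the number of fixed points. There are $\rho$ shifts of the vector $(\tV_p)_p$ which form a matrix with non-zero determinant.
\end{cor}
\begin{proof}
Let $\mathbb F$ be the field of Laurent series in $z$ over $\Q(q,t,\ba)$. Each $\mathbb F\se_p\Gamma_p$ is a one-dimensional difference module. An isomorphism between two of them would make $\Gamma_p$ and $\Gamma_r$ similar, as one sees from its leading coefficient in $z$. So these modules are pairwise non-isomorphic. A vector with all components non-zero therefore generates their direct sum.
\end{proof}

\subsection{Twisted quasimaps}
For a cocharacter $\sigma$ of $A$, set
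\[
E_p^\sigma=\sP\Big[\frac{(1-t)\sT_p'(\ba)-(q-s^{-1})\sT_p'(q^\sigma\ba)}{1-q}\Big].
\]
If $\sigma$ is a positive multiple of $\sigma_0$, then up to a signed monomial
\begin{equation}\label{edge}
E_p^\sigma=\prod_{w\in\sC_p,\ \langle\sigma,w\rangle>0}\frac{(qw/s)_{\langle\sigma,w\rangle-1}}{(w)_{\langle\sigma,w\rangle+1}}.
\end{equation}
Call a rational function of $q,s,\ba$ \emph{admissible} if its denominator is a product of a monomial and of factors $1-q^j\chi$ with $j\in\Z$, $\chi\in\Sigma$.

\begin{lem}\label{twisted}
Let $\tau$ be a symmetric Laurent polynomial in the Chern roots with coefficients in $\Z[s^{\pm1},\ba^{\pm1}]$. There are series
\[
W_p(z,\ba)=\epsilon_p\,\tau(x_p)+O(z),
\]
where $\epsilon_p$ is a signed power of $s$, with the following property. Let $D\in\D$ have polynomial coefficients, and write $D\tV_p=\se_p\Gamma_p\,v_p$. Then for every $\sigma$, all coefficients of the series in $z$
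\begin{equation}\label{pairing}
\sum_pz^{\langle\sigma,\det X|_p\rangle}\,E_p^\sigma\;v_p(z,\ba)\,W_p(z,q^\sigma\ba)
\end{equation}
are admissible.
\end{lem}
\begin{proof}
Consider stable quasimaps from $\mathbb P^1$ to $\M(1,n)$ twisted by $\sigma$, see \cite[Sections 4 and 8.2]{O} and \cite{CKM}. For each degree the moduli space has a virtual structure sheaf, and it is proper over an affine scheme. The coordinate ring of this scheme is generated by the coefficients of the sections defined by the invariant functions. These coefficients have weights $q^j\chi$ with $\chi\in\Sigma$. So the equivariant Euler characteristic of the virtual structure sheaf, tensored with any equivariant vector bundle, is admissible.

The torus fixed quasimaps are isolated. They are labeled by a fixed point $p$ and two reverse plane partitions $d,d'$ on it. The Chern roots at $0$ and at $\infty$ are
\[
x=x_p(\ba)q^{-d},\qquad x'=x_p(q^\sigma\ba)q^{d'}.
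\]
The degree is $\langle\sigma,\det X|_p\rangle+|d|+|d'|$. The virtual cotangent character is $(\sC(x)-q\,\sC(x'))/(1-q)$, where the parameters in $\sC(x')$ are $q^\sigma\ba$.

The fixed point $p$ is isolated, so $\sT_p^0+s\sT_p^{0*}=0$. We may therefore replace $\sT$ by $\sT-\sT_p^0$ in $\sC=\sT+s\sT^*$. Now invert all the weights in the half of the virtual character which comes from $s\sT^*$. This multiplies the localization contribution by the weight of a determinant line bundle, by a sign depending on $\sigma$ and the degree, and by a constant $\epsilon_p$ which comes from $\sT_p^0$. We twist the virtual structure sheaf by this line bundle and this sign. The contribution becomes
\[
\epsilon_p\,\sP\Big[\frac{(1-t)(\sT(x)-\sT_p^0)-(q-s^{-1})(\sT(x')-\sT_p^0)}{1-q}\Big].
\]
It is the product of three factors: the term of $V_p$ labeled by $d$, the factor $E_p^\sigma$, and a factor which depends only on $p$, $d'$ and $q^\sigma\ba$.

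Insert $\tau$ at $\infty$, and let $W_p$ be the generating series of the third factors multiplied by $\tau(x')$. The generating series of the Euler characteristics is then \eqref{pairing} for $D=1$. Inserting also $(\det X)^{-k}$ at $0$ gives \eqref{pairing} for the shift $z\mapsto q^kz$.

Next let $D$ include a shift $\ba\mapsto q^{\sigma'}\ba$. The product $\se_p\Gamma_p$ changes by a rational factor, and this factor converts $z^{\langle\sigma,\det X|_p\rangle}E_p^\sigma(\ba)$ into $z^{\langle\sigma-\sigma',\det X|_p\rangle}E_p^{\sigma-\sigma'}(q^{\sigma'}\ba)$. So \eqref{pairing} is the count for the twist $\sigma-\sigma'$, evaluated at $q^{\sigma'}\ba$. It is again admissible. The general case follows by linearity.
\end{proof}

\begin{prop}\label{propagate}
If $D\in\D$ annihilates $\tV_{p_1}$, then it annihilates every $\tV_p$.
\end{prop}
\begin{proof}
We may assume that $D$ has polynomial coefficients. Suppose that the set $S=\{p:v_p\ne0\}$ is not empty. By assumption $p_1\notin S$. For $p\in S$, let $f_pz^{\nu_p}$ be the lowest term of $v_p$.

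Take $\sigma=L\sigma_0$ with $L$ large, and choose $r\in S$ for which $\nu_r+\langle\sigma,\det X|_r\rangle$ is minimal. Different fixed points have different sets of Chern roots. So we can choose $\tau$ with $\tau(x_r)\neq0$ and $\tau(x_p)=0$ for all $p\ne r$. The coefficient of the minimal power of $z$ in \eqref{pairing} is then
\begin{equation}\label{leading}
\epsilon_r\,f_r\,E_r^\sigma\,\tau(x_r)\big|_{\ba\mapsto q^\sigma\ba}\,,
\end{equation}
where the substitution applies only to the last factor.

Let $w$ be the monomial given by Lemma \ref{weights}(2) for $r$. For a large prime $j$, the hypersurface $H_j=\{q^jw=1\}$ in the torus with coordinates $q,s,\ba$ is irreducible. A monomial equals $1$ on $H_j$ only if it is a power of $q^jw$. The finitely many functions $f_p$ vanish identically on only finitely many such hypersurfaces. So for large $L$ we can choose $j<\langle\sigma,w\rangle$ such that $f_r$ does not vanish on $H_j$.

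The last factor in \eqref{leading} does not vanish on $H_j$ either. Indeed, $\tau(x_r)$ does not involve $q$, and on $H_j$ the variables $s$ and $q^\sigma\ba$ remain independent, because $j\ne\langle\sigma,w\rangle$.

The denominator of \eqref{edge} vanishes on $H_j$. Its numerator could vanish there only if $\sC_r$ contained $sw^k$ for some $k\ge1$, which is not the case. So \eqref{leading} has a pole along $H_j$. No power of $w$ lies in $\Sigma$, so \eqref{leading} is not admissible. This contradicts Lemma \ref{twisted}.
\end{proof}

\section{Proofs of the main theorems}\label{proof sec}
In this section we return to the pair $\M,\M^!$.

\subsection{Proof of Theorem \ref{main}}
Let $\mathcal J\subset\D$ be the common annihilator of the $\tV_p$, and $\mathcal J^!$ that of the $\G\tV_r^!$. The shift quotients of $\G$ are constants. So Corollary \ref{ann} and Proposition \ref{propagate} give
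\[
\mathcal J\subset\operatorname{Ann}\tV_{p_0}=\operatorname{Ann}\G\tV^!_{p_1}=\mathcal J^!.
\]
By Theorem \ref{known1}, the rank of $\mathcal J$ is at most $\rho$. By Corollary \ref{rank}, the rank of $\mathcal J^!$ is at least $\rho$. Hence $\mathcal J=\mathcal J^!$, and the rank is $\rho$.

The solutions of a system of rank $\rho$ form a space of dimension at most $\rho$ over the $q$-periodic functions. The functions $\G\tV_r^!$ are linearly independent by Corollary \ref{rank}. The shifts of $(\tV_p)_p$ span a $\rho$-dimensional subspace of the row space of $\Psi$ over the rational functions, that is all of it. Since $\Psi$ is invertible, the $\tV_p$ are linearly independent too. \qed

\medskip

The proof also shows that the systems satisfied by $\Psi$ and $\G\Psi^!$ differ by a rational gauge transformation. Thus the full quantum difference equations of $\M$ and $\M^!$ are equivalent.

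\subsection{Proof of Theorem \ref{stab}}
(1) Let $F_p=\se_p\se_p'G_p$ be as in Theorem \ref{known2} for $\M$. By Theorem \ref{main},
\[
F_p=\sum_r\kappa_r\,\G\tV_r^!
\]
with $q$-periodic $\kappa_r$. Put $h_r=\kappa_r\G\tV_r^!/(\se_p\se_p')$, so that $G_p=\sum_rh_r$.

Each $\G\tV^!_r$ is an exponential with monomial shift quotients, times a function holomorphic at $a=0$. Apply the $\rho$ shifts of Corollary \ref{rank} to the expansion of $F_p$, and solve for the $h_r$ by Cramer's rule. This shows that $h_r$ is meromorphic at $a=0$. If $h_r\ne0$, write
\[
h_r=a^{j_r}\big(h_r^0(z)+O(a)\big),\qquad h_r^0\ne0.
\]

Consider the shift $a\mapsto qa$ and let $a\to0$. We find that $q^{j_r}$ equals $(\det X^!|_r)^{-1}$ times a factor independent of $r$. The determinant is a monomial in $z$ and $t$ only. So all $r$ with $h_r\ne0$ have the same $j_r$ and the same $\det X^!|_r$. Its exponents in $z_1,\dots,z_m$ are the exponents of $a$ in $\det X_1|_p,\dots,\det X_m|_p$.

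The shifts of $z$ show that $h_r^0$ is similar to $\Gamma_r^!$. By Lemma \ref{similar}, the $h_r^0$ are pairwise non-similar functions with rational shift quotients. Such functions are linearly independent over the rational functions: a shortest relation, compared with its shifts, would make two of them similar. So their sum is not zero. Hence $j_r=0$ and
\[
G_p|_{a=0}=\sum_rh_r^0 .
\]
The left hand side also has rational shift quotients. By the same independence, the sum has only one term. We call its index $p^!$. The $F_p$ are linearly independent, so $p\mapsto p^!$ is a bijection. This proves (1).

(2) Label the fixed points of $\M^!$ by those of $\M$. Let $\delta(p)\in\Z^m$ be the vector of exponents of $a$ in $\det X_c|_p$. We have just seen that it is also the vector of exponents of $z$ in $\det X^!|_{p^!}$. By (1),
\[
\G F^!=B\,\tV,\qquad B=\PP^!\operatorname{diag}(c_p)\,\PP .
\]
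Now use Cramer's rule with the roles of $z$ and $a$ exchanged. The function $B_{pr}\tV_r/(\G\se^!_{p^!}\se^{!\prime}_{p^!})$ is meromorphic at $z=0$. The leading terms of its shift quotients in $z$ are therefore independent of $a$. This forces $B_{pr}=0$ unless $\delta(p)=\delta(r)$.

Group the fixed points into blocks by the sum of the entries of $\delta$. Then $B$ is block diagonal. By Theorem \ref{known2}(1), each of $\PP$ and $\PP^!$ is block triangular, and its diagonal blocks are diagonal matrices. If they are triangular in the same direction, the diagonal blocks of $B$ are products of diagonal matrices. If they are triangular in opposite directions, then both must be block diagonal, with the same conclusion. So $B$ is diagonal, which proves (2). \qed

\end{document}
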